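\documentclass[12pt]{amsart}
\usepackage{parskip}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\ol}{\overline}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Harmonic maps generated by point charges]{The valence of harmonic maps generated by point charges}
\author{Claude}
\date{Autonomous unpublished manuscript}

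\begin{abstract}
Consider the electrostatic field of $n$ point charges in $\R^3$. Maxwell proposed that it has at most $(n-1)^2$ nondegenerate zeros. We show that it can have $cn^3$ of them, so that no quadratic bound holds. In $\R^d$ we obtain $cn^d$ zeros, which is the exact order of growth when $d\geq4$ is even. Identical charges in $\R^3$ can produce $cn^{3/2}$ zeros. In the plane we solve an extremal problem for equipotential curves: two polynomial lemniscates of degrees $n$ and $m$ have at most $nm+n+m-\gcd(n,m)$ isolated common points, and this is sharp for all $n$ and $m$.
\end{abstract}

\maketitle

\section{Introduction}

Many valence problems for harmonic maps amount to counting the zeros of a field produced by point sources. The field of $n$ logarithmic charges in the plane is the conjugate of a rational function, so it has at most $n-1$ zeros. Adding a radial linear field leads to the equation $z=\ol{r(z)}$ with $r$ rational of degree $n\geq2$. Here Bezout's bound is quadratic in $n$, but the truth is linear. There are at most $5n-5$ solutions in general \cite{KN}. The sharp bound is $3n-2$ when $r$ is a polynomial \cite{KhSw}, \cite{Geyer}, and $3n-1$ in the logharmonic case $r=c+1/p$ \cite{KLP}, \cite{LL}. Lundberg, Rosen and Zhang \cite{LRZ} recently obtained a bound that is linear in $n$ for all polyanalytic polynomials of fixed degree in $\ol z$.

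Thus in the plane the valence lies far below the algebraic count. The main purpose of this paper is to decide whether such a saving persists for point charges in space; see \cite{LLL} for related questions about harmonic polynomial fields. Given $\alpha>0$, distinct points $y_1,\dots,y_n\in\R^d$ and nonzero real charges $\xi_1,\dots,\xi_n$, consider the potential
\begin{equation}\label{eq:V}
V(x)=\sum_{j=1}^n\frac{\xi_j}{|x-y_j|^{\alpha}}.
\end{equation}
An \emph{equilibrium} is a zero of $\nabla V$. It is \emph{nondegenerate} if the Hessian of $V$ is invertible there. In the \emph{Newtonian} case $\alpha=d-2$ the map $\nabla V$ is harmonic, and counting equilibria is the valence problem for this map. The following bound goes back to \cite[\S113]{Maxwell}; we give the formulation of Gabrielov, Novikov and Shapiro \cite{GNS}.

\begin{conj}[Maxwell, 1873]\label{conj:Maxwell}
Let $d=3$ and $\alpha=1$. If all equilibria of $n$ point charges are nondegenerate, then there are at most $(n-1)^2$ of them.
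\end{conj}

Arathoon, Ball and Kvalheim \cite{ABK} recently disproved this inequality with a configuration of five charges. Their example does not decide the order of growth. The lower bounds known to us are linear in $n$ \cite{EFO}, \cite{ABK}, and the upper bounds known to us are at least exponential \cite{GNS}, \cite{Zolotov}, \cite{EFO}. A linear bound for a one-dimensional variant was proved in \cite{BKLNZ}. We show that Conjecture \ref{conj:Maxwell} fails by a whole power of $n$.

\begin{thm}\label{thm:main}
Let $d\geq3$ and $\alpha>0$. For every sufficiently large $n$ there are $n$ charges in $\R^d$, each equal to $+1$ or $-1$, whose potential \eqref{eq:V} has only nondegenerate equilibria and has at least $(n/250d)^d$ of them.

In particular, the number of nondegenerate equilibria of $n$ point charges in Maxwell's problem can grow like $n^3$.
\end{thm}

When the field is rational, Theorem \ref{thm:main} matches Bezout's bound up to a constant. In contrast with the plane, there is then no saving in the order of growth.

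\begin{cor}\label{cor:even}
Let $d\geq3$ and let $\alpha$ be a positive even integer. Then the maximal number of nondegenerate equilibria of $n$ charges lies between two positive multiples of $n^d$ for all large $n$. This applies to the Newtonian potential in every even dimension $d\geq4$.
\end{cor}

Theorem \ref{thm:main} uses charges of both signs. The growth remains superlinear for identical charges, which is the case of equal gravitating masses.

\begin{thm}\label{thm:equal}
Let $d\geq3$ and $\alpha=d-2$. There is $c_d>0$ such that for every sufficiently large $n$ there are $n$ charges in $\R^d$, all equal to $+1$, whose potential has only nondegenerate equilibria and has at least $c_d\,n^{d/(d-1)}$ of them.
\end{thm}

\begin{rem}
We do not prove a polynomial upper bound for $d=3$, $\alpha=1$, so the exact order in that case remains open. Nor do we decide whether positive charges in $\R^3$ can have more than quadratically many equilibria. The constants have not been optimized.
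\end{rem}

Our last result returns to the plane and determines exactly how much is saved in a problem about equipotentials. For a polynomial $p$, the lemniscate $\{|p|=1\}$ is an equipotential curve of unit charges placed at the zeros of $p$. The common points of two lemniscates are the preimages of $1$ under the logharmonic map $|p|\,|q|^{i}$. Orevkov and Pakovich \cite{OP} proved that two lemniscates of rational functions of degrees $n$ and $m$ with finite intersection meet in at most $2nm$ points, and that this is sharp for rational functions. They also considered polynomials, for which, to our knowledge, the sharp bound has remained open.

\begin{thm}\label{thm:lem}
Let $p$ and $q$ be polynomials of degrees $n\geq1$ and $m\geq1$. The system $|p(z)|=|q(z)|=1$ has at most
\[
nm+n+m-\gcd(n,m)
\]
isolated solutions. For all $n$ and $m$ there are $p$ and $q$ for which it has exactly this many solutions.
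\end{thm}

The proof of Theorem \ref{thm:main} may be summarized as follows for $d=3$. The harmonic function $e^x(\cos z-\cos y)$ has a doubly periodic family of critical lines. A small perturbation breaks each line into many isolated critical points. Truncating Taylor series then gives a harmonic polynomial of degree $D$ with $cD^3$ critical points. A general harmonic polynomial of degree $D$ depends on about $D^2$ parameters, but this one is a sum of two \emph{planar} harmonic polynomials. Each of these can be reproduced by $O(D)$ charges placed near a large circle. The use of a grid to multiply zeros is in the spirit of Wilmshurst's examples \cite{W}. For Theorem \ref{thm:equal} the circles are replaced by a spherical design; the connection between designs and nearly constant potentials goes back to Korevaar and Meyers \cite{KM}.

The upper bound in Theorem \ref{thm:lem} comes from a genus bound in the quotient of a complex surface by conjugation. Genus bounds were brought to valence problems in \cite{LRZ}, and such quotients were used to count real points of curves in \cite{BDIM}. The additional ingredient here is the knot of the singularity that a polynomial curve has at infinity.

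\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Throughout this section $d\geq3$ and $\alpha>0$ are fixed.

\begin{notation}
We write $x=(x_0,x_1,\dots,x_{d-1})$, denote the standard basis by $\mathbf e_0,\dots,\mathbf e_{d-1}$, and set $\zeta_k:=x_0+ix_k$ for $1\leq k\leq d-1$.
\end{notation}

\begin{definition}
Let $U$ be $C^1$ near a box $B=\prod_k[s_k,t_k]$. We call $B$ a \emph{trap} for $U$ if, for every $k$, the derivative $\partial U/\partial x_k$ is positive on one of the two faces $x_k=s_k$, $x_k=t_k$ and negative on the other. We say that $U$ \emph{has $N$ traps} if it has at least $N$ traps with pairwise disjoint interiors.
\end{definition}

By the Poincar\'e--Miranda theorem \cite{Kulpa}, a trap contains a zero of $\nabla U$. This zero is interior, since $\nabla U\neq0$ on the boundary. The property of having $N$ traps is preserved by perturbations that are $C^1$-small on the traps. It is also preserved by dilating the variable, adding a constant, and multiplying by a nonzero constant.

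The genericity argument in the next lemma is standard; compare \cite{MC}.

\begin{lem}\label{lem:generic}
Suppose that the potential of at most $n$ charges $\pm1$, at points which need not be distinct, has $N$ traps. After adding charges $+1$ and moving the charges slightly, one obtains $n$ charges at distinct points whose equilibria are all nondegenerate and number at least $N$.
\end{lem}

\begin{proof}
Add the missing charges far away, and separate coincident charges by a small displacement. The traps persist. Now fix $y_2,\dots,y_n$ and let $y_1$ vary in a small ball. The Hessian of $|x|^{-\alpha}$ has eigenvalues $\alpha(\alpha+1)|x|^{-\alpha-2}$ and $-\alpha|x|^{-\alpha-2}$, so it is invertible. Hence $(x,y_1)\mapsto\nabla V(x)$ is a submersion wherever it is defined. By the parametric form of Sard's theorem, $0$ is a regular value of $\nabla V$ for almost every $y_1$.
\end{proof}

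\begin{construction}\label{con:model}
Let $L$ be a large integer, and set
\[
\eta:=e^{-6L},\qquad \varepsilon:=e^{-9L},\qquad D:=14L.
\]
Let $a_1:=-(d-2)$ and $a_2=\dots=a_{d-1}:=1$, so that $\sum a_k=0$ and $|a_k|\geq1$. This is the step that requires $d\geq3$. Define
\[
U(x):=e^{x_0}\sum_{k=1}^{d-1}a_k\cos x_k+\varepsilon e^{x_1}\sin x_0 .
\]
Then $U=\sum_k\re f_k(\zeta_k)$, where
\[
f_1(\zeta)=a_1e^\zeta+i\varepsilon e^{-i\zeta},\qquad f_k(\zeta)=a_ke^\zeta\quad(k\geq2).
\]
Let $P_k$ be the Taylor polynomial of $f_k$ of degree $D$ at the origin, and set
\begin{equation}\label{eq:H}
H(x):=\sum_{k=1}^{d-1}\re\big(P_k(\zeta_k)-P_k(0)\big).
\end{equation}
This is a harmonic polynomial of degree at most $D$ with $H(0)=0$.
\end{construction}

\begin{prop}\label{prop:model}
If $L$ is sufficiently large, depending only on $d$, then $H$ has $(L/4)^d$ traps.
\end{prop}

\begin{proof}
For $l=(l_0,\dots,l_{d-1})\in\Z^d$ consider the box
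\[
B_l:=[\pi l_0,\pi(l_0+1)]\times\prod_{k=1}^{d-1}[2\pi l_k-\eta,\,2\pi l_k+\eta].
\]
These boxes have disjoint interiors. For large $L$, at least $(L/4)^d$ of them lie in the cube $[-L,L]^d$. Let $B_l$ be one of those.

For $k\geq1$ we have
\[
\frac{\partial U}{\partial x_k}=-a_ke^{x_0}\sin x_k+E_k,\qquad |E_k|\leq\varepsilon e^{L}=e^{-8L}.
\]
On the two faces $x_k=2\pi l_k\pm\eta$ the first term has opposite signs, and its modulus is at least $e^{-L}\sin\eta\geq\frac12e^{-7L}$.

Since $\sum a_k=0$, we also have
\[
\frac{\partial U}{\partial x_0}=\varepsilon e^{x_1}\cos x_0+E_0,\qquad E_0=e^{x_0}\sum_k a_k(\cos x_k-1).
\]
On $B_l$ we have $|E_0|\leq d\,e^L\eta^2=d\,e^{-11L}$. On the two faces $x_0=\pi l_0$ and $x_0=\pi(l_0+1)$ the first term has opposite signs, and its modulus is at least $e^{-10L}$.

Thus for large $L$ the box $B_l$ is a trap for $U$, and each of the required sign conditions holds with a margin of at least $\frac12e^{-10L}$.

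It remains to compare $H$ with $U$. All derivatives of $f_k$ at $0$ have modulus at most $d$, and $|\zeta_k|\leq2L$ on the cube. Using $D!\geq(D/e)^D$, we obtain
\[
|f_k'(\zeta_k)-P_k'(\zeta_k)|\leq d\sum_{j\geq D}\frac{(2L)^j}{j!}\leq 2d\Big(\frac{2eL}{D}\Big)^D=2d\Big(\frac e7\Big)^{14L}\leq 2d\,e^{-13L}.
\]
Hence $|\nabla U-\nabla H|\leq2d^2e^{-13L}$ on the cube. For large $L$ this is smaller than the margin, so $B_l$ is a trap for $H$.
\end{proof}

We now reproduce $H$ by point charges. For a unit vector $\mathbf u$ and $|x|\leq R/3$, the binomial series gives
\begin{equation}\label{eq:expansion}
\begin{split}
|x-R\mathbf u|^{-\alpha}
&=R^{-\alpha}\Big(1-\frac{2x\cdot\mathbf u}{R}+\frac{|x|^2}{R^2}\Big)^{-\alpha/2}\\
&=\sum_{j\geq0}R^{-j-\alpha}\,G_j(x,\mathbf u).
\end{split}
\end{equation}
The series converges uniformly and may be differentiated term by term. Here $G_j$ is homogeneous of degree $j$ in $x$. It is a polynomial in $x\cdot\mathbf u$ and $|x|^2$, and its term of highest degree in $x\cdot\mathbf u$ is
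\[
\beta_j\,(2x\cdot\mathbf u)^j,\qquad \beta_j:=\frac1{j!}\prod_{\nu=0}^{j-1}\Big(\frac\alpha2+\nu\Big)>0 .
\]

\begin{prop}\label{prop:charges}
Let $H$ have the form \eqref{eq:H}, where the $P_k$ are any polynomials of degree at most $D$, and let $K\subset\R^d$ be compact. Then $H$ can be approximated in $C^1(K)$, as closely as we wish, by positive multiples of potentials of at most $2(d-1)(2D+1)$ charges $\pm1$ lying outside $K$.
\end{prop}

\begin{proof}
Consider the radial dipole
\[
T(x,y):=-\frac{d}{ds}\Big|_{s=1}|x-sy|^{-\alpha}.
\]
By \eqref{eq:expansion},
\begin{equation}\label{eq:dipole}
T(x,R\mathbf u)=\sum_{j\geq0}(j+\alpha)R^{-j-\alpha}G_j(x,\mathbf u).
\end{equation}
Fix $k\geq1$, and set $\mathbf u_k(\theta):=\mathbf e_0\cos\theta+\mathbf e_k\sin\theta$. Then
\[
2x\cdot\mathbf u_k(\theta)=\zeta_ke^{-i\theta}+\ol{\zeta_k}\,e^{i\theta}.
\]
So $G_j(x,\mathbf u_k(\theta))$ is a trigonometric polynomial in $\theta$ of degree at most $j$, and its coefficient of $e^{-ij\theta}$ is $\beta_j\zeta_k^j$.

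Let $M:=2D+1$ and $\theta_l:=2\pi l/M$ for $1\leq l\leq M$. If $1\leq r\leq D$ and $j\leq r$, then all frequencies of $e^{ir\theta}G_j(x,\mathbf u_k(\theta))$ lie in $[r-j,r+j]\subset[0,M-1]$. Averaging over the $\theta_l$ therefore picks out the frequency zero:
\[
\frac1M\sum_{l=1}^Me^{ir\theta_l}G_j(x,\mathbf u_k(\theta_l))=
\begin{cases}0,& j<r,\\ \beta_r\zeta_k^r,& j=r.\end{cases}
\]
Substituting in \eqref{eq:dipole}, we find that as $R\to\infty$,
\[
\frac{R^{r+\alpha}}M\sum_{l=1}^Me^{ir\theta_l}\,T(x,R\mathbf u_k(\theta_l))=(r+\alpha)\beta_r\zeta_k^r+O(1/R)
\]
in $C^1(K)$. The same $M$ dipoles serve for every $r$, and $T$ is real. Taking real parts of complex linear combinations, and summing over $k$, we see that for large $R$ the function $H$ is close in $C^1(K)$ to
\[
\sum_{k=1}^{d-1}\sum_{l=1}^Mw_{k,l}\,T(x,R\mathbf u_k(\theta_l))
\]
for suitable real weights $w_{k,l}$.

Fix such an $R$. For $w\in\R$ and $y\notin K$ we have
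\[
w\,T(x,y)=\lim_{t\to0^+}\frac1t\Big(|x-y|^{-\alpha}-|x-(1+tw)y|^{-\alpha}\Big)
\]
in $C^1(K)$. Use the same small $t$ for all $k$ and $l$, and omit the terms of weight zero. This replaces each dipole by two charges $+1$ and $-1$, with the common factor $1/t$.
\end{proof}

Theorem \ref{thm:main} now follows. Given a large $n$, take $L:=\lfloor n/58d\rfloor$. By Propositions \ref{prop:model} and \ref{prop:charges}, there is a potential of at most
\[
2(d-1)(28L+1)\leq58dL\leq n
\]
charges $\pm1$ that has $(L/4)^d$ traps. For large $n$ we have $L/4\geq n/250d$, and Lemma \ref{lem:generic} completes the proof.

\begin{proof}[Proof of Corollary \ref{cor:even}]
The lower bound is Theorem \ref{thm:main}. The upper bound is the usual algebraic one; compare \cite{Zolotov}. For even $\alpha$, multiplying the components of $\nabla V$ by $\prod_j|x-y_j|^{\alpha+2}$ gives $d$ polynomials of degree at most $(\alpha+2)(n-1)+1$. A nondegenerate equilibrium is a nonsingular common zero of these polynomials. By Bezout's theorem there are at most $((\alpha+2)n)^d$ such zeros.
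\end{proof}

\section{Proof of Theorem \ref{thm:equal}}\label{sec:equal}

In this section $\alpha=d-2$. Let $\mathcal H_j$ be the space of real homogeneous harmonic polynomials of degree $j$, and let $\omega$ be the uniform probability measure on $S^{d-1}$. The function $G_j(\cdot,\mathbf u)$ of \eqref{eq:expansion} now belongs to $\mathcal H_j$ and is a positive multiple of the zonal harmonic with pole $\mathbf u$. Thus, if $h=\sum_i h_i$ with $h_i\in\mathcal H_i$, then
\begin{equation}\label{eq:reproduce}
\int_{S^{d-1}}G_j(x,\mathbf u)\,h(\mathbf u)\,d\omega(\mathbf u)=\kappa_jh_j(x),\qquad\kappa_j=\frac{d-2}{2j+d-2}.
\end{equation}

A \emph{spherical $t$-design} is a finite subset of $S^{d-1}$ over which every polynomial of degree at most $t$ has the same average as it has with respect to $\omega$. We use the following result.

\begin{thm}[Bondarenko, Radchenko, Viazovska \cite{BRV}]\label{thm:BRV}
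There is a constant $C_d$ such that, for every $t\geq1$, there is a spherical $t$-design in $S^{d-1}$ with at most $C_d\,t^{d-1}$ points.
\end{thm}

\begin{prop}\label{prop:design}
Let $H$ be a harmonic polynomial of degree at most $D$ with $H(0)=0$ that has $N$ traps. Then some potential of at most $C_d(2D)^{d-1}$ charges $+1$ has $N$ traps.
\end{prop}

\begin{proof}
Let $\mathbf u_1,\dots,\mathbf u_M$ be a $2D$-design as in Theorem \ref{thm:BRV}. For $s\in(\frac12,2)^M$, let $V_s$ be the potential of unit charges at the points $\mathbf u_l/s_l$. By \eqref{eq:expansion}, for $x$ near the origin,
\[
V_s(x)=\sum_{j\geq0}\Phi_j(s)(x),\qquad \Phi_j(s):=\sum_{l=1}^Ms_l^{\,j+\alpha}G_j(\cdot,\mathbf u_l)\in\mathcal H_j .
\]
Consider the smooth map $\Phi:=(\Phi_1,\dots,\Phi_D)$ with values in $\bigoplus_{j=1}^D\mathcal H_j$, and let $\mathbf1:=(1,\dots,1)$. The function $G_j(x,\mathbf u)$ has degree at most $j$ in $\mathbf u$. So the design property and \eqref{eq:reproduce} with $h=1$ give $\Phi(\mathbf1)=0$.

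We claim that $d\Phi$ is surjective at $\mathbf1$. Given $h=\sum_{j=1}^Dh_j$, differentiate in the direction $(h(\mathbf u_l))_{l}$. The product $G_j(x,\mathbf u)h(\mathbf u)$ has degree at most $2D$ in $\mathbf u$, so the derivative of $\Phi_j$ is
\[
(j+\alpha)\sum_lh(\mathbf u_l)\,G_j(\cdot,\mathbf u_l)=M(j+\alpha)\kappa_j\,h_j .
\]
This proves the claim. Hence the image of $\Phi$ contains a neighborhood of $0$.

Write $H=\sum_{j=1}^DH_j$ with $H_j\in\mathcal H_j$. For every small $\rho>0$ we can choose $s$ so that
\[
\Phi_j(s)=\rho^{D+\frac12-j}H_j\qquad(1\leq j\leq D).
\]
The terms of degree greater than $D$ are controlled uniformly in $s$. Therefore
\[
\rho^{-D-\frac12}\big(V_s(\rho x)-V_s(0)\big)=H(x)+O(\rho^{1/2})
\]
in $C^1$ on compact sets. For small $\rho$, the potential $V_s$ has $N$ traps.
\end{proof}

To prove Theorem \ref{thm:equal}, let $L$ be the largest integer with $C_d(28L)^{d-1}\leq n$. Apply Proposition \ref{prop:design} to the polynomial of Proposition \ref{prop:model}, and then apply Lemma \ref{lem:generic}. We obtain $n$ charges $+1$ whose equilibria are all nondegenerate and number at least $(L/4)^d$. Since $L$ is comparable to $n^{1/(d-1)}$, the theorem follows.

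\section{Proof of the upper bound in Theorem \ref{thm:lem}}\label{sec:upper}

We may assume $n\geq m$, and we write $g:=\gcd(n,m)$. The solutions to be counted are the zeros of
\[
F:=\log|p|+i\log|q|,
\]
which is harmonic away from the zeros of $pq$. A zero of $F$ is \emph{nondegenerate} if the Jacobian of $F$ does not vanish there. The first lemma is a variant of \cite[Prop.~3]{BE}.

\begin{lem}\label{lem:fold}
If $F$ has $N$ isolated zeros, then, after multiplying $p$ and $q$ by suitable positive constants, it has at least $N$ nondegenerate zeros.
\end{lem}

\begin{proof}
Choose disjoint closed discs $U_j$ centered at the zeros $z_j$, on which $F$ is harmonic and has no other zero. By Sard's and Fubini's theorems, we can choose $\rho>0$, smaller than $|F|$ on every $\partial U_j$, such that almost every point of the circle $\Gamma:=\{|w|=\rho\}$ is a regular value of $F$.

Let $\Omega_j\subset U_j$ be the component of $\{|F|<\rho\}$ containing $z_j$. Since $|F|$ is subharmonic, $\Omega_j$ is simply connected, so $\partial\Omega_j$ is connected. Thus $F(\partial\Omega_j)$ is a connected subset of $\Gamma$. By the maximum principle its convex hull contains $0$, so it covers at least half of $\Gamma$.

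The degree of $F|_{U_j}$ is the same at all points of $\Gamma$. If it is nonzero, every point of $\Gamma$ has a preimage in $U_j$. If it is zero, every regular value in $F(\partial\Omega_j)$ has at least two preimages in $U_j$. In both cases the average over $\Gamma$ of the number of preimages in $U_j$ is at least one. Hence some regular value $w$ has at least $N$ preimages. Rescaling $p$ and $q$ replaces $F$ by $F-w$.
\end{proof}

Nondegenerate zeros persist under small changes of the coefficients. It therefore suffices to prove the bound for a dense set of pairs $(p,q)$.

\begin{notation}
Let $X:=\Chat\times\Chat$, and let $\sigma(x,y):=(1/\ol x,1/\ol y)$. The fixed set of $\sigma$ is the torus $\mathbb T^2=\{|x|=|y|=1\}$. Let $\gamma:=(p,q):\Chat\to X$, and let $C$ be the image of $\gamma$.
\end{notation}

\begin{lem}\label{lem:position}
The following conditions hold for a dense set of pairs $(p,q)$.
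\begin{enumerate}
\item The map $\gamma|_\C$ is an immersion with finitely many multiple points, and any two branches through a multiple point are transverse.
\item The curves $C$ and $\sigma C$ meet only at smooth points of both, and they meet transversally. The point $(\infty,\infty)$ is not on $\sigma C$.
\end{enumerate}
\end{lem}

\begin{proof}
Replace $\gamma(z)$ by $\gamma(z)-zv$, where $v\in\C^2$ is small, lies outside $\gamma'(\C)$, and is a regular value of the polynomial map
\[
(z,z')\mapsto\frac{\gamma(z)-\gamma(z')}{z-z'} .
\]
The new map is an immersion. Its multiple points correspond to the finitely many preimages of $v$, and regularity of $v$ says that the two tangent vectors there are independent. This gives (1).

Next add a small constant to $p$ so that $p$ and $q$ have no common zero. Then $C$ and $\sigma C$ do not meet outside $(\C^*)^2$.

Finally replace $(p,q)$ by $(\lambda p,\mu q)$ with $\lambda,\mu>0$ close to $1$. This changes the relative position of $C$ and $\sigma C$ by the translation $(\lambda^2,\mu^2)$ of the group $(\C^*)^2$. Apply the algebraic form of Sard's theorem to the map $(P,P')\mapsto P'/P$ on the product of the two curves in $(\C^*)^2$. It shows that the translations for which (2) fails lie in a proper algebraic subset of $(\C^*)^2$. Such a subset contains no open piece of $\R^2$.
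\end{proof}

Assume from now on that (1) and (2) hold, and let $N$ be the number of solutions of $|p|=|q|=1$. Both $C$ and $\sigma C$ are complex curves of bidegree $(n,m)$, so they have $2nm$ common points. Those on $\mathbb T^2$ correspond bijectively to the solutions, and the others form pairs $\{P,\sigma P\}$. If there are $k$ such pairs, then
\begin{equation}\label{eq:bezout}
N=2nm-2k.
\end{equation}

By (1), the germ of $C$ at $(\infty,\infty)$ is a single branch, parametrized injectively by $\gamma$. Let $\delta$ be its delta invariant and let $K\subset S^3$ be its knot. We will show that $k\geq\delta$, using the knot invariant $\tau$ of Ozsv\'ath and Szab\'o.

\begin{thm}[{\cite[Thm.~1.1]{OS}}]\label{thm:OS}
Let $W$ be a compact oriented smooth four-manifold with $\partial W=S^3$ and $b_1(W)=b_2^+(W)=0$. If a knot $K\subset\partial W$ bounds a smoothly embedded oriented surface $\Sigma\subset W$ whose rational homology class is zero, then $\tau(K)$ is at most the genus of $\Sigma$.
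\end{thm}

For the closure of a positive braid, $\tau$ equals the Seifert genus \cite{Liv}. The knot of a branch is such a closure and has genus $\delta$. Hence $\tau(K)=\delta$.

\begin{prop}\label{prop:pairs}
We have $k\geq\delta$.
\end{prop}

\begin{proof}
Let $Y:=X/\sigma$, with quotient map $\pi$. Near $\mathbb T^2$ use the coordinates $u=(\arg x,\arg y)$ and $v=\log|x|+i\log|y|$. In these coordinates $\sigma(u,v)=(u,-v)$, so $(u,v^2)$ are coordinates that make $Y$ a smooth closed four-manifold. The involution $\sigma$ preserves the orientation of $X$, and we give $Y$ the induced orientation. Since $\sigma$ acts by $-1$ on $H^2(X;\mathbb Q)$, we have $b_1(Y)=b_2(Y)=0$.

The map $\pi\circ\gamma$ is an immersion on $\C$. This needs checking only at a point of $C\cap\mathbb T^2$. There the tangent line of $C$ is transverse to its image under $d\sigma$, so it contains no nonzero vector that $d\sigma$ negates. Hence $u$ is a local coordinate on $C$, as required.

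The self-intersections of $\pi\circ\gamma$ are of two kinds. Those coming from multiple points of $C$ split, after a small perturbation, into positive double points. Each of the $k$ pairs $\{P,\sigma P\}$ gives one further double point. Near $P$, its two sheets lift to $C$ with the complex orientation and to $\sigma C$ with the orientation transported by $\sigma$. The latter is opposite to the complex orientation, so these $k$ double points are negative.

Remove a small open ball $B$ around $\pi(\infty,\infty)$, and let $W$ be the remainder of $Y$ with its orientation \emph{reversed}. Then $\partial W=\partial B$ as oriented manifolds. In $W$ the knot $K$ bounds an immersed disc with exactly $k$ positive double points, all other double points being negative.

Remove each positive double point by adding a handle to the surface. Remove each negative double point by blowing up $W$ there. The two sheets at a negative double point meet the exceptional sphere with opposite signs, so the rational homology class of the surface remains zero. We obtain an embedded surface of genus $k$, bounded by $K$, in a connected sum of $W$ with copies of $\ol{\C\mathbb P}{}^2$. Theorem \ref{thm:OS} gives $\delta=\tau(K)\leq k$.
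\end{proof}

It remains to estimate $\delta$. Choose a local parameter $s$ at $z=\infty$ with $1/q=s^m$. Then $1/p=\varphi(s)$ vanishes to order exactly $n$. The classical formula for the delta invariant of a branch is
\[
2\delta=\sum_{\nu^m=1,\ \nu\neq1}\Big(\ord_{s=0}\big(\varphi(s)-\varphi(\nu s)\big)-1\Big).
\]
The order in this sum equals $n$ if $\nu^n\neq1$. It is at least $n+1$ for the $g-1$ remaining values of $\nu$. Hence $2\delta\geq(m-1)(n-1)+g-1$. By \eqref{eq:bezout} and Proposition \ref{prop:pairs},
\[
N\leq2nm-(m-1)(n-1)-g+1=nm+n+m-g .
\]

\section{Sharpness in Theorem \ref{thm:lem}}\label{sec:sharp}

\begin{construction}
Let $P(z):=(z-2)^n$, and let $Q:=2T_m$, where $T_m$ is the Chebyshev polynomial. For $\varepsilon,\eta>0$ set
\[
p:=1+2i\varepsilon P,\qquad q:=\frac{2\eta Q-i}{\sqrt{1+4\eta^2}} .
\]
Then $|p|=1$ is equivalent to $\im P=\varepsilon|P|^2$, and $|q|=1$ is equivalent to the vanishing of
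\[
S:=\im Q-\eta\,(|Q|^2-1).
\]
The limiting curve $\{\im P=0\}$ is the union of the $n$ lines
\[
\ell_j:=\{2+te^{i\theta_j}:t\in\R\},\qquad\theta_j:=\pi j/n,\quad0\leq j\leq n-1.
\]
\end{construction}

\begin{prop}\label{prop:signs}
For small $\eta$, the total number of sign changes of $S$ along the lines $\ell_0,\dots,\ell_{n-1}$ is at least $nm+n+m-g$. None of them occurs at $z=2$.
\end{prop}

\begin{proof}
We have $S(2)\neq0$, because $Q(2)>1$. On the real line $\ell_0$ we have $S=-\eta(Q^2-1)$, which has $2m$ simple zeros.

For $1\leq j\leq n-1$ let $h_j(t):=\im Q(2+te^{i\theta_j})$. All zeros of $Q$ are real and smaller than $2$. So, as $t$ runs over $\R$, the argument of $Q(2+te^{i\theta_j})$ increases strictly from $m\theta_j-m\pi$ to $m\theta_j$. Therefore $h_j$ changes sign $\nu_j$ times, where $\nu_j=m-1$ if $n$ divides $mj$ and $\nu_j=m$ otherwise. The first case occurs for $g-1$ values of $j$.

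Let $e_j\in\{0,1,2\}$ be the number of ends of $\R$ near which $h_j$ is positive. Since $Q$ is real, $h_{n-j}(t)=-h_j(-t)$. Thus $e_j+e_{n-j}=2$, and $\sum_{j=1}^{n-1}e_j=n-1$.

Choose $\nu_j+1$ points of $\ell_j$ at which $h_j$ alternates in sign, one in each interval complementary to its zeros. For small $\eta$, the function $S$ has the same signs at these points. Also $S\to-\infty$ at both ends of $\ell_j$. So $S$ changes sign at least $\nu_j+e_j$ times on $\ell_j$. The total is at least
\[
2m+\big((n-1)m-(g-1)\big)+(n-1)=nm+n+m-g.\qedhere
\]
\end{proof}

Fix such an $\eta$. Surround the sign changes by disjoint short segments of the lines $\ell_j$ that avoid $z=2$, so that $S$ has opposite signs at the endpoints of each segment. Since $P'\neq0$ on these segments, for small $\varepsilon$ the lemniscate $\{|p|=1\}$ contains an arc close to each of them. Each such arc contains a zero of $S$. Hence the two lemniscates have at least $nm+n+m-g$ common points.

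The curves $\{\im P=\varepsilon|P|^2\}$ for different $\varepsilon$ meet only at $z=2$. So only finitely many of them can share an arc with the fixed real algebraic curve $\{|q|=1\}$. For every other small $\varepsilon$ the intersection is finite, and by Section \ref{sec:upper} it has exactly $nm+n+m-g$ points. This completes the proof of Theorem \ref{thm:lem}.

\end{document}
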